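\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Rk}[equation]{Remark}

\newcommand{\g}{\(\mathrm{G}_2\)}
\newcommand{\CH}{\mathcal{H}_3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\w}{\wedge}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Unboundedness above of the Hitchin functional on torsion-free classes]{Unboundedness above of the Hitchin functional on the classes of torsion-free \g\ 3-forms}
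\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mayther proved that the Hitchin functional on closed \g\ 3-forms is unbounded above on two explicit closed 7-manifolds, neither of which admits a torsion-free \g-structure. This paper shows that the functional can be unbounded above on the cohomology class of a torsion-free \g\ 3-form. This happens for every twisted connected sum, for every closed 7-manifold with holonomy \(\SU(3)\), and for Joyce's first manifold with holonomy \g. In the last two cases the functional is already unbounded on the torsion-free forms in the class. On Joyce's manifold, apart from countably many rays of classes, every class containing one torsion-free form contains a family of them whose volumes are dense in \((0,\infty)\). The proofs increase the volume in a direction which is not exact, and then restore the cohomology class by a diffeomorphism.
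\end{abstract}

\maketitle

\section{Introduction}

Let \(M\) be a closed, connected, oriented 7-manifold. A 3-form \(\phi\) on \(M\) is a \emph{\g\ 3-form} if every cotangent space has a positively oriented basis, called a \g-basis, in which
\begin{equation}\label{std}
\phi=\theta^{123}+\theta^{145}+\theta^{167}+\theta^{246}-\theta^{257}-\theta^{347}-\theta^{356}.
\end{equation}
This is an open condition. Declaring \g-bases to be orthonormal gives a metric \(g_\phi\), a volume form \(\vol_\phi\) and a Hodge star. The form \(\phi\) is \emph{torsion-free} if \(\dd\phi=0\) and \(\dd{*\phi}=0\). Equivalently \(\phi\) is parallel \cite{FG}, and then the holonomy of \(g_\phi\) lies in \g.

For \(a\in H^3(M;\R)\), let \(a_+\) be the set of closed \g\ 3-forms representing \(a\). The Hitchin functional is
\[
\CH:a_+\to(0,\infty),\qquad \CH(\phi)=\int_M\vol_\phi .
\]
Its critical points are the torsion-free forms in \(a_+\), and they are local maxima \cite{Hit}. In connection with the Laplacian flow, which is the gradient flow of \(\CH\), Bryant \cite{Bry} raised the question of whether \(\CH\) is bounded above; see also \cite[\S3.3]{Don}.

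Explicit solutions of the flow give homogeneous examples where it is not \cite[\S6]{Bry}. Mayther \cite{May1} used a scaling argument to prove unboundedness on two explicit manifolds: the product of a Nakamura manifold with a circle, and the manifold of Fern\'andez--Fino--Kovalev--Mu\~noz \cite{FFKM}. He also proved that the infimum of \(\CH\) is always zero \cite{May2}. None of these examples of unboundedness admits a torsion-free \g\ 3-form. The case of manifolds which do admit one is singled out as open in \cite[\S5.3]{May1}, and to our knowledge it has remained so. This paper proves unboundedness for three such families.

The first example is the simply connected manifold \(M_J\), with \(b^2=12\) and \(b^3=43\), on which Joyce \cite{Joy1} first constructed metrics with holonomy \g. It is described in \S\ref{J-constr}, together with Joyce's closed \g\ 3-forms \(\phi_t\) and three classes \(\tau_\alpha,\tau_\beta,\tau_\gamma\in H_3(M_J;\Z)\). Call a real cohomology class \emph{irrational} if it is not a real multiple of a rational class. The classes which are not irrational lie on countably many lines.

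\begin{Thm}\label{J-Thm}
Let \(\mathcal C\subset H^3(M_J;\R)\) be the open cone of classes which are positive on \(\tau_\alpha\), \(\tau_\beta\) and \(\tau_\gamma\).
\begin{enumerate}
\item The class of every torsion-free \g\ 3-form on \(M_J\) lies in \(\mathcal C\).
\item For every irrational \(a\in\mathcal C\), the values of \(\CH\) on the torsion-free forms in \(a_+\) are dense in \((0,\infty)\).
\item For all sufficiently small \(t>0\), whether or not \([\phi_t]\) is irrational, there are torsion-free forms \(\phi^{(n)}\in[\phi_t]_+\) with \(\CH(\phi^{(n)})\to\infty\). When rescaled to have diameter one, the manifolds \((M_J,g_{\phi^{(n)}})\) converge to \([0,1]\) in the Gromov--Hausdorff sense.
\end{enumerate}
\end{Thm}

All of these torsion-free forms have holonomy exactly \g. Thus the cohomology class of a holonomy \g\ structure does not determine it up to diffeomorphism, and need not even bound its volume. In particular the period map, which is a local diffeomorphism from the moduli space to \(H^3\), can be infinite-to-one. Its injectivity and its image are among the questions recorded in \cite[\S4.2]{Ken}.

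The second family consists of the twisted connected sums of Kovalev \cite{Kov} and Corti--Haskins--Nordstr\"om--Pacini \cite{CHNP}, which are recalled in \S\ref{TCS}.

\begin{Thm}\label{TCS-Thm}
Let \(\phi\) be the torsion-free \g\ 3-form on any twisted connected sum \(M\). Then \(\CH\) is unbounded above on \([\phi]_+\). If \(b^2(M)=0\) and \(b^3(M)\ge3\), then \(\CH\) is also unbounded above on \(a_+\) for every irrational class \(a\) with \(\int_M p_1(M)\cup a<0\).
\end{Thm}

The last inequality holds for the class of every torsion-free \g\ 3-form on \(M\). The third family includes the product of a circle with any Calabi--Yau threefold of holonomy \(\SU(3)\).

\begin{Thm}\label{CY-Thm}
Let \(\phi\) be a torsion-free \g\ 3-form on a closed 7-manifold, such that the holonomy group of \(g_\phi\) is \(\SU(3)\). Then \(\CH\) is unbounded above on the set of torsion-free forms in \([\phi]_+\).
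\end{Thm}

There is also a result which does not depend on any particular construction. Define the rational subspace
\[
K(M)=\left\{w\in H^3(M;\R)\ \middle|\ w\cup p_1(M)=0\ \text{ and }\ w\cup x\cup y=0\ \text{ for all }x,y\in H^2(M;\R)\right\}.
\]

\begin{Thm}\label{Gen-Thm}
Let \(M\) be simply connected with \(\dim K(M)\ge2\), and let \(a\in H^3(M;\R)\setminus K(M)\) be irrational. If \(\phi\) is a closed \g\ 3-form with \([\phi]\in a+K(M)\), then \(a_+\) contains forms whose volumes are arbitrarily close to \(\CH(\phi)\). If \(\phi\) is torsion-free, then these forms can be taken to be torsion-free.
\end{Thm}

\begin{Cor}\label{Max-Cor}
Let \(M\) be simply connected with \(\dim K(M)\ge2\), and let \(\phi\) be a torsion-free \g\ 3-form with irrational class. Unless \([*\phi]\cup K(M)=0\), the set \([\phi]_+\) contains a torsion-free form of strictly greater volume than \(\phi\).
\end{Cor}

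When \(b^2(M)=0\), the exceptional case is that \([*\phi]\) is proportional to \(p_1(M)\), a condition which also occurs in \cite{Wan}.

The scaling argument of \cite{May1} adds to \(\phi\) large multiples of an exact form along which the volume grows. At a torsion-free \(\phi\), which is a critical point, no exact form increases the volume to first order. We therefore add a form \(\eta\) which is not exact. If \(M\) is simply connected and \([\eta]\) is a rational class in \(K(M)\), then the classes \([\phi]+s[\eta]\), for \(s\) in an arithmetic progression, are carried back to \([\phi]\) by diffeomorphisms. The resulting criterion is Proposition \ref{Crit}. Its exact case contains both unboundedness theorems of \cite{May1}; see Remark \ref{May-Rk}.

The topological input is of a familiar kind. For 2-connected 7-manifolds, much more precise results on realising automorphisms of cohomology are known \cite{CN,Kre}, and for simply connected manifolds one has Sullivan's general theory \cite{Sul}. We give a direct construction of the diffeomorphisms that we need, whose action on homology is like that of the barbell diffeomorphisms of \cite{BG}. The use of dense orbits in a period domain follows Verbitsky's work on hyperk\"ahler manifolds \cite{Ver}. Joyce manifolds were stretched along a neck by Kovalev--Nordstr\"om \cite{KN}, and Thakar \cite{Tha} has studied mapping classes of infinite order on another Joyce manifold.

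Two limitations should be stated. Firstly, we do not prove that \(\CH\) is unbounded above on every class. The method gives nothing for the flat torus, or for a torsion-free class on a simply connected manifold with \(K(M)=0\). Secondly, our diffeomorphisms are not isotopic to the identity, and we do not know whether the forms of large volume can be joined to \(\phi\) by paths in \([\phi]_+\). Whether a torsion-free form maximises \(\CH\) on its own path component of \([\phi]_+\), which is the question relevant to the Laplacian flow, remains open.

\section{Unboundedness of \(\CH\) via scaling and diffeomorphisms}\label{Method}

We start with some linear algebra, which slightly extends the scaling in \cite[Lem.\ 2.1]{May1}. Let \(\phi\) be a \g\ 3-form on a vector space and let \(\xi\) be a unit covector. Regard forms on \(\ker\xi\) as forms on the whole space, by orthogonal projection. Then \(\phi=\xi\w\omega+\rho\), where \(\omega\) is the Hermitian form and \(\rho\) is the real part of the complex volume form of an \(\SU(3)\)-structure on \(\ker\xi\).

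\begin{Lem}\label{Alg}
Let \(\kappa\) be a real 2-form on \(\ker\xi\) whose \((1,1)\)-part has eigenvalues \(\kappa_1,\kappa_2,\kappa_3\ge0\) with respect to \(\omega\). Then for all \(s\ge0\), the form \(\phi+s\,\xi\w\kappa\) is a \g\ 3-form, and
\[
\vol_{\phi+s\,\xi\w\kappa}=\prod_{i=1}^3(1+s\kappa_i)^{1/3}\,\vol_\phi .
\]
\end{Lem}

\begin{proof}
The group \g\ acts transitively on unit covectors, with stabiliser \(\SU(3)\). So there is a \g-basis in which \(\xi=\theta^1\) and \(\kappa^{1,1}=\kappa_1\theta^{23}+\kappa_2\theta^{45}+\kappa_3\theta^{67}\). Put \(\lambda_i=1+s\kappa_i\) and \(\Lambda=(\lambda_1\lambda_2\lambda_3)^{1/3}\). Multiply \(\theta^1\) by \(\Lambda\), and multiply \(\theta^{2i}\) and \(\theta^{2i+1}\) by \((\lambda_i/\Lambda)^{1/2}\). The result is a \g-basis for \(\phi'=\phi+s\,\xi\w\kappa^{1,1}\), and \(\vol_{\phi'}=\Lambda\vol_\phi\).

The form \(\kappa-\kappa^{1,1}\) has type \((2,0)+(0,2)\), so it equals \(u\hk\rho\) for some \(u\in\ker\xi\). The shear \(v\mapsto v+s\,\xi(v)u\) has determinant one, and it pulls \(\phi'\) back to \(\phi'+s\,\xi\w(u\hk\rho)=\phi+s\,\xi\w\kappa\).
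\end{proof}

The following name is borrowed from the analogous operation in symplectic geometry \cite{LM}.

\begin{Defn}
Let \(\phi\) be a closed \g\ 3-form on \(M\). A closed 3-form \(\eta\) is \emph{inflating} for \(\phi\) if at each point it equals \(\xi\w\kappa\) for some \(\xi\) and \(\kappa\) as in Lemma \ref{Alg}, and the function \(g_\phi(\eta,\phi)=\kappa_1+\kappa_2+\kappa_3\) is not identically zero.
\end{Defn}

If \(\eta\) is inflating, then \(\phi+s\eta\) is a closed \g\ 3-form for all \(s\ge0\), and
\begin{equation}\label{growth}
\CH(\phi+s\eta)\ \ge\ \int_M\bigl(1+s\,g_\phi(\eta,\phi)\bigr)^{1/3}\vol_\phi\ \longrightarrow\ \infty\qquad\text{as }s\to\infty .
\end{equation}

Next we construct the diffeomorphisms. Angle brackets denote the evaluation of cohomology on homology.

\begin{Prop}\label{Transv}
Let \(M\) be a closed, oriented, simply connected 7-manifold and let \(w\in K(M)\) be a rational class. There is an integer \(N\ge1\) with the following property. For every \(z\in H_3(M;\Z)\) with \(\ip wz=0\), there is an orientation-preserving diffeomorphism \(f\) of \(M\) such that
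\[
f^*a=a+N\ip az\,w\qquad\text{for all }a\in H^3(M;\R).
\]
\end{Prop}

\begin{proof}
We build an h-cobordism from \(M\) to itself by two surgeries on \(M\times[0,1]\). Homology has integer coefficients.

\emph{Step 1: spheres representing \(w\) and \(z\).} Since \(M\) is simply connected, there is Whitehead's exact sequence \cite{Whi}
\[
\pi_4(M)\to H_4(M)\to H_4\bigl(K(\pi_2M,2)\bigr)\to\pi_3(M)\to H_3(M)\to0 .
\]
The rational cohomology of the Eilenberg--MacLane space \(K(\pi_2M,2)\) is the polynomial algebra on \(H^2(M;\Q)\). A positive multiple of \(w\) is Poincar\'e dual to an integral class in \(H_4(M)\). All products of two classes of degree 2 vanish on this class, so its image in \(H_4(K(\pi_2M,2))\) is torsion. Hence for some \(N\ge1\) there is a map \(\sigma:S^4\to M\) whose real homology class is Poincar\'e dual to \(Nw\). Moreover \(\ip{p_1(M)}{\sigma}=0\).

By the same sequence and general position, \(z\) is represented by an embedded 3-sphere \(Z\subset M\). Its normal bundle is trivial, because \(\pi_2\SO(4)=0\).

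\emph{Step 2: the first surgery.} Let \(X=M\times[0,1]\), with boundary components \(M_0\) and \(M_1\). Frame \(Z\times\{\frac12\}\) using a framing of \(Z\) and the direction of the interval, and take a thin tubular neighbourhood \(S^3\times D^5\subset M\times(\frac13,\frac23)\). Let \(E\) be the complement of its interior, and put
\[
V=E\cup_{S^3\times S^4}(D^4\times S^4),\qquad m=\{0\}\times S^4\subset V .
\]
Then \(V\) is simply connected. The part of \(Z\times[0,\frac12]\) lying in \(E\) is capped off by a disc \(D^4\times\{\mathrm{pt}\}\). This gives a 4-disc \(\Delta\subset V\) with boundary \(Z\subset M_0\), which meets \(m\) transversally in one point.

Since \(H_*(X,M_0)=0\), we have \(H_k(E,M_0)\cong H_{k+1}(X,E)\). This group is \(\Z\) for \(k=4,7\), generated by \(\{\mathrm{pt}\}\times S^4\) and \(S^3\times S^4\) respectively, and is zero otherwise. The group \(H_k(V,E)\) is \(\Z\) for \(k=4,8\) and zero otherwise, and \(H_8(V,E)\to H_7(E,M_0)\) is an isomorphism. Therefore
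\begin{equation}\label{HV}
H_4(V,M_0)=\Z[m]\oplus\Z[\Delta],\qquad H_k(V,M_0)=0\quad(k\ne4).
\end{equation}

\emph{Step 3: the second surgery.} Regard \(\sigma\) as a map into \(M\times\{\frac14\}\subset E\), and consider the spherical class \([m]+[\sigma]\in H_4(V)\). The sphere \(m\) has trivial normal bundle and is disjoint from \(\sigma\), and \(\sigma\) can be pushed off itself along the interval. So \([m]+[\sigma]\) has self-intersection zero, and \(p_1(V)\) vanishes on it.

By the Whitney trick in the simply connected 8-manifold \(V\), this class is represented by an embedded 4-sphere \(S\) in the interior of \(V\). The normal bundle of \(S\) has Euler class and first Pontryagin class zero. These two classes classify oriented rank 4 bundles over \(S^4\), so the normal bundle is trivial. Let \(V'\) be the complement of the interior of a tubular neighbourhood \(S\times D^4\), and put
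\[
W=V'\cup_{S^4\times S^3}(D^5\times S^3)\ \subset\ U=V\cup_{S^4\times D^4}(D^5\times D^4).
\]
Thus \(W\) is a simply connected, oriented cobordism from \(M_0\) to \(M_1\).

Let \(\iota:H_4(V,\partial V)\to\Z\) be the intersection number with \(S\). The disc \(\Delta\) crosses the level \(M\times\{\frac14\}\) along \(Z\), so
\begin{equation}\label{iota}
\iota(\Delta)=\Delta\cdot m+\Delta\cdot\sigma=\pm1\pm N\ip wz=\pm1 .
\end{equation}
In \(H_4(V,M_0)\) we have \([S]=[m]\), because \(\sigma\) is homotopic to a map into \(M_0\). By \eqref{HV}, it follows that \(H_*(U,M_0)\) is a single copy of \(\Z\) in degree 4, generated by \(\Delta\). By excision, \(H_*(U,W)\) is also a single copy of \(\Z\) in degree 4, and the image of \(\Delta\) in it is \(\pm\iota(\Delta)\). So \eqref{iota} shows that \(H_*(U,M_0)\to H_*(U,W)\) is an isomorphism, and hence \(H_*(W,M_0)=0\). By Lefschetz duality, \(H_*(W,M_1)=0\) as well.

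Thus \(W\) is an h-cobordism, and so it is a product \cite{Mil}. Writing \(i_0,i_1:M\to W\) for the two boundary inclusions, we obtain an orientation-preserving diffeomorphism \(f\) of \(M\) with \(i_1\) homotopic to \(i_0\circ f\).

\emph{Step 4: the action of \(f\).} Represent a class \(y\in H_3(M)\) by a cycle avoiding the tubular neighbourhood of \(Z\), and let \(C\subset E\) be the product of this cycle with \([0,1]\). Then \(C\) misses \(m\), so \(\iota(C)=C\cdot\sigma=\pm N\ip wy\). By \eqref{iota} there is a sign \(\epsilon\), independent of \(y\), such that \(\iota\) vanishes on \(C-\epsilon N\ip wy\Delta\). The sequence
\[
H_4(V',\partial V)\to H_4(V,\partial V)\xrightarrow{\ \iota\ }\Z
\]
is exact, so the boundary of this relative cycle is zero in \(H_3(V')\), and hence in \(H_3(W)\). With suitable orientations, this says that \(i_{1*}y=i_{0*}\bigl(y+\epsilon N\ip wy z\bigr)\). Therefore \(f_*y=y+\epsilon N\ip wy z\), and dually \(f^*a=a+\epsilon N\ip az w\). In particular \(f^*w=w\), so replacing \(f\) by its inverse reverses the sign \(\epsilon\).
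\end{proof}

Combining the two ingredients gives a criterion for unboundedness.

\begin{Prop}\label{Crit}
Let \(\phi\) be a closed \g\ 3-form on \(M\), let \(\eta\) be inflating for \(\phi\), and put \(w=[\eta]\). Suppose that either
\begin{enumerate}
\item \(w=0\); or
\item \(M\) is simply connected, \(w\) is a rational class in \(K(M)\), and \([\phi]\notin\R w\).
\end{enumerate}
Then there are \(c>0\) and an orientation-preserving diffeomorphism \(f\) such that
\begin{equation}\label{orbit}
(f^n)^*[\phi]=[\phi]+ncw\qquad\text{for all }n\ge0 .
\end{equation}
Consequently \(\CH\) is unbounded above on \([\phi]_+\).
\end{Prop}

\begin{proof}
If \(w=0\), take \(f\) to be the identity. Otherwise the annihilator of \(w\) is a rational hyperplane in \(H_3(M;\R)\), on which \([\phi]\) does not vanish identically. So there is an integral class \(z\) with \(\ip wz=0\) and \(\ip{[\phi]}z>0\). Proposition \ref{Transv} then gives \eqref{orbit}, with \(c=N\ip{[\phi]}z\).

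The forms \((f^{-n})^*(\phi+nc\eta)\) lie in \([\phi]_+\). Since \(\CH\) is invariant under diffeomorphisms, their volumes tend to infinity by \eqref{growth}.
\end{proof}

\begin{Rk}\label{May-Rk}
Both unboundedness theorems of \cite{May1} fall under case (1). In the notation of that paper, on the product of the Nakamura manifold with a circle one takes the exact form \(\eta=\alpha g^1\w\omega\).

On the manifold of \cite{FFKM}, take \(\eta=h\,\theta^{123}\). Here \(h\ge0\) is the pull-back of a bump function on the base of the \(T^4\)-fibration, chosen so that \(\eta\) is supported where the orbifold form has not been modified. On the orbifold, \(\eta\) is cohomologous to a multiple of \(\theta^{123}=\dd\theta^{25}\). The class of \(\eta\) on the resolution is the pull-back of its class on the orbifold, so it is zero.
\end{Rk}

\section{Irrational classes}

We shall use the following facts about a torsion-free \g\ 3-form \(\phi\) on a closed manifold \(M\).
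\begin{itemize}
\item[(F1)] There is a smooth family of torsion-free \g\ 3-forms \(\phi_b\), defined for \(b\) in a neighbourhood of \([\phi]\) in \(H^3(M;\R)\), with \([\phi_b]=b\) and \(\phi_{[\phi]}=\phi\) \cite[\S10.4]{Joy2}.
\item[(F2)] If \(M\) is simply connected, then \(g_\phi\) has holonomy \g, \(\int_Mp_1(M)\cup[\phi]<0\), and \(\int_Mx\cup x\cup[\phi]<0\) for all non-zero \(x\in H^2(M;\R)\) \cite[\S10.2]{Joy2}. In particular, \([\phi]\notin K(M)\).
\end{itemize}

\begin{Lem}\label{Dense}
Let \(M\) and \(a\) be as in Theorem \ref{Gen-Thm}, and write \(K=K(M)\). The closure of the orbit of \(a\) under the orientation-preserving diffeomorphisms of \(M\) contains \(a+K\).
\end{Lem}

\begin{proof}
For a non-zero rational class \(w\in K\), consider the subgroup
\[
A_w=\{\ip az\mid z\in H_3(M;\Z),\ \ip wz=0\}\subset\R .
\]
By Proposition \ref{Transv}, the orbit contains \(a+N\lambda w\) for all \(\lambda\in A_w\). So if \(A_w\) is dense, then the closure of the orbit contains \(a+\R w\).

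Let \(P\) be the smallest rational subspace containing \(a\). As \(a\) is irrational, \(\dim P\ge2\). Suppose that \(A_w\) is not dense. Then it is cyclic, so the restriction of \(a\) to the annihilator of \(w\) is a real multiple of a rational functional. Hence \(a\in\R q+\R w\) for some rational \(q\). This forces \(P=\R q+\R w\), so \(\dim P=2\) and \(w\in P\cap K\). Since \(a\notin K\), the space \(P\cap K\) is then a line.

Thus \(A_w\) is dense for all rational \(w\in K\) outside at most one line. As \(\dim K\ge2\), these \(w\) are dense in \(K\), and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Gen-Thm}]
Given \(\varepsilon>0\), consider the set of classes containing a closed \g\ 3-form \(\phi'\) with \(|\CH(\phi')-\CH(\phi)|<\varepsilon\). This set is open, since being a \g\ 3-form is an open condition. It is invariant under orientation-preserving diffeomorphisms, and it meets \(a+K(M)\). By Lemma \ref{Dense} it meets the orbit of \(a\), and so it contains \(a\). For torsion-free forms the argument is the same, with openness supplied by (F1).
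\end{proof}

\begin{proof}[Proof of Corollary \ref{Max-Cor}]
Choose \(w\in K(M)\) with \(\int_Mw\cup[*\phi]>0\). The derivative of \(\vol_\phi\) in the direction \(\dot\phi\) is \(\frac13\dot\phi\w{*\phi}\). So in the family of (F1), the form \(\phi_{[\phi]+sw}\) has greater volume than \(\phi\) for small \(s>0\). Apply Theorem \ref{Gen-Thm} to this form, with \(a=[\phi]\), noting that \(a\notin K(M)\) by (F2).
\end{proof}

\section{The unboundedness above of \(\CH\) on Joyce's manifold}

\subsection{The construction of \((M_J,\phi_t)\)}\label{J-constr}

The construction is taken from \cite{Joy1} and \cite[\S\S11.5, 12.2]{Joy2}. Let \(\Gamma\cong\Z_2^3\) be the group acting on \(T^7=\R^7/\Z^7\) with generators
\begin{align*}
\alpha(x)&=(x^1,x^2,x^3,-x^4,-x^5,-x^6,-x^7),\\
\beta(x)&=(x^1,-x^2,-x^3,x^4,x^5,\tfrac12-x^6,-x^7),\\
\gamma(x)&=(-x^1,x^2,-x^3,x^4,\tfrac12-x^5,x^6,\tfrac12-x^7).
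\end{align*}
For \(\mu\in(0,\infty)^7\), let \(\varphi_\mu\) be the flat, \(\Gamma\)-invariant \g\ 3-form obtained by putting \(\theta^i=\mu_i\,\dd x^i\) in \eqref{std}. Only \(\alpha\), \(\beta\) and \(\gamma\) among the non-trivial elements have fixed points. The singular set of \(T^7/\Gamma\) consists of twelve disjoint 3-tori, four in each of the coordinate directions \(123\), \(145\) and \(246\). All of them lie in \(\{x^7\in\frac14\Z\}\).

Each singular torus has a neighbourhood \(T^3\times(B/\{\pm1\})\), where \(B\subset\mathbb C^2\) is a ball of small radius \(\zeta\). On it
\[
\varphi_\mu=\delta^{123}+\delta^1\w\omega_1+\delta^2\w\omega_2+\delta^3\w\omega_3,
\]
where \((\delta^i)\) is a parallel orthonormal coframe on \(T^3\) and \((\omega_i)\) is a flat hyperk\"ahler triple whose K\"ahler form is \(\omega_1\). Replacing each \(B/\{\pm1\}\) by its blow-up \(\tilde B\) at the origin gives the manifold \(M_J\). It is simply connected, with \(b^2=12\) and \(b^3=43\). As \(\mu\) varies, the resolutions form a smooth family over a contractible base, and we identify them by trivialising this family.

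The forms \(\omega_2\) and \(\omega_3\) extend over \(\tilde B\). For small \(t>0\), replace \(\omega_1\) by a K\"ahler form \(\omega_1(t)\) on \(\tilde B\) which is the Eguchi--Hanson form of scale \(t\) for \(r\le\frac12\zeta\) and is \(\omega_1\) for \(r\ge\frac34\zeta\). In the intervening annulus, \(\omega_1(t)-\omega_1\) and its derivatives are \(O(t^4)\). This defines a closed \g\ 3-form \(\phi_{\mu,t}\) on \(M_J\), and
\begin{equation}\label{J-vol}
\CH(\phi_{\mu,t})\to\tfrac18\mu_1\cdots\mu_7\qquad\text{as }t\to0 .
\end{equation}
We write \(\phi_t\) for \(\phi_{\mu,t}\) when \(\mu=(1,\dots,1)\), and in this case we take \(\zeta<\frac1{16}\).

For fixed \(\mu\), there are 3-forms \(\psi_{\mu,t}\) with \(\dd^*\psi_{\mu,t}=\dd^*\phi_{\mu,t}\) which are supported in the annular regions and are \(O(t^4)\) together with their derivatives. The injectivity radius is at least a constant multiple of \(t\), and the curvature is \(O(t^{-2})\). So the hypotheses of the following theorem hold for some \(A\) independent of \(t\).

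\begin{Thm}[Joyce {\cite[Thm.\ 11.6.1]{Joy2}}]\label{Perturb}
For each \(A>0\) there are \(t_0,C>0\), depending only on \(A\), with the following property. Let \(0<t\le t_0\), let \(\phi\) be a closed \g\ 3-form on a closed 7-manifold, and let \(\psi\) be a 3-form with \(\dd^*\psi=\dd^*\phi\). Suppose that, with respect to \(g_\phi\),
\[
\|\psi\|_{L^2}\le At^4,\quad \|\psi\|_{C^0}\le At^{1/2},\quad \|\dd^*\psi\|_{L^{14}}\le A,\quad \mathrm{inj}\ge t/A,\quad \|\mathrm{Rm}\|_{C^0}\le At^{-2}.
\]
Then \([\phi]_+\) contains a torsion-free form \(\tilde\phi\) with \(\|\tilde\phi-\phi\|_{C^0}\le Ct^{1/2}\).
\end{Thm}

It will be important that \(t_0\) and \(C\) do not depend on the volume or the diameter.

Consider the coordinate tori \(T^3\times\{y\}\subset T^7\) in the direction \(123\), where \(y\in T^4\). From the formulae for \(\alpha\), \(\beta\) and \(\gamma\), such a torus meets a fixed set only if \(y\) lies in a finite union of subtori of codimension at least two. The remaining \(y\) form a connected set, so the corresponding tori all define the same class \(\tau_\alpha\in H_3(M_J;\Z)\). In the same way, the directions \(145\) and \(246\) define classes \(\tau_\beta\) and \(\tau_\gamma\). Then
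\begin{equation}\label{periods}
\ip{[\phi_{\mu,t}]}{\tau_\alpha}=\mu_1\mu_2\mu_3,\qquad
\ip{[\phi_{\mu,t}]}{\tau_\beta}=\mu_1\mu_4\mu_5,\qquad
\ip{[\phi_{\mu,t}]}{\tau_\gamma}=\mu_2\mu_4\mu_6 .
\end{equation}

\subsection{The unboundedness of \(\CH\)}

\begin{Lem}\label{KJ}
The space \(K(M_J)\) is the annihilator of \(\tau_\alpha\), \(\tau_\beta\) and \(\tau_\gamma\). It has dimension 40.
\end{Lem}

\begin{proof}
A basis of \(H^2(M_J;\R)\) is given by the Poincar\'e duals \(e_1,\dots,e_{12}\) of the exceptional loci \(T^3\times\mathbb{CP}^1\). These loci are disjoint, so \(e_i\cup e_j=0\) for \(i\ne j\). The exceptional curve in \(\tilde B\) has self-intersection \(-2\). Hence
\begin{equation}\label{esq}
\int_{M_J}a\cup e_j\cup e_j=-2\ip a{\tau(j)}\qquad\text{for all }a\in H^3(M_J;\R),
\end{equation}
where \(\tau(j)\in\{\tau_\alpha,\tau_\beta,\tau_\gamma\}\) is the class of \(T^3\times\{\mathrm{pt}\}\) in the \(j\)th copy of \(T^3\times\tilde B\).

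Now use a metric which is a product on each \(T^3\times\tilde B\) and is flat near the boundaries of these regions and outside them. Its Pontryagin form is a sum of pull-backs of compactly supported 4-forms on the copies of \(\tilde B\). So \(p_1(M_J)\) is Poincar\'e dual to a linear combination of the \(\tau(j)\). This identifies \(K(M_J)\). The three classes are linearly independent by \eqref{periods}, which gives the dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{J-Thm}(1) and (2)]
Part (1) follows from (F2) and \eqref{esq}.

For (2), let \(a\in\mathcal C\) be irrational and let \(v>0\). Put
\[
\mu_1=\mu_2=\mu_4=1,\qquad \mu_3=\ip a{\tau_\alpha},\qquad \mu_5=\ip a{\tau_\beta},\qquad \mu_6=\ip a{\tau_\gamma},
\]
and choose \(\mu_7\) so that \(\frac18\mu_1\cdots\mu_7=v\). By \eqref{periods} and Lemma \ref{KJ}, \([\phi_{\mu,t}]\in a+K(M_J)\). For small \(t\), Theorem \ref{Perturb} gives a torsion-free form in the class \([\phi_{\mu,t}]\), and by \eqref{J-vol} its volume tends to \(v\) as \(t\to0\). Since \(a\notin K(M_J)\), Theorem \ref{Gen-Thm} shows that \(a_+\) contains torsion-free forms with volumes arbitrarily close to \(v\).
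\end{proof}

\subsection{The large volume limit}

\begin{proof}[Proof of Theorem \ref{J-Thm}(3)]
The group \(\Gamma\) acts on the coordinate \(x^7\) with fundamental domain \([0,\frac14]\). The subgroup acting trivially on \(x^7\) is \(\{1,\alpha\beta\}\), which acts freely on \(T^6\). So \(M_J\) contains a neck
\[
Y\times\left(\tfrac1{16},\tfrac3{16}\right),\qquad Y=T^6/\langle\alpha\beta\rangle .
\]
On the neck \(\phi_t=\dd x^7\w\omega+\rho\) is flat, where \(\omega=\dd x^{16}-\dd x^{25}-\dd x^{34}\) and \(\rho\) are pulled back from \(Y\).

Let \(\chi\ge0\) be a smooth function of \(x^7\), supported in \((\frac7{64},\frac9{64})\) and with integral one. Define
\[
\eta=\chi\,\dd x^7\w\omega
\]
on the neck, and extend it by zero. Then \(\eta\) is inflating for \(\phi_t\). Its class \(w\) is rational, because it is the image of the rational class \([\omega]\) under the Gysin map \(H^2(Y)\to H^3(M_J)\). The form \(\eta\) vanishes on tori along which \(x^7\) is constant, so \(w\in K(M_J)\) by Lemma \ref{KJ}. By \eqref{periods}, \([\phi_t]\notin K(M_J)\). Thus Proposition \ref{Crit} provides \(c>0\) and \(f\) satisfying \eqref{orbit} for \(\phi=\phi_t\).

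Fix \(s\ge0\) and introduce a coordinate \(u\) on the neck with \(\dd u=(1+s\chi)\,\dd x^7\). Then \(\phi_t+s\eta=\dd u\w\omega+\rho\) on the neck, while \(\phi_t+s\eta=\phi_t\) elsewhere. So the only effect of adding \(s\eta\) is to lengthen the flat neck by \(s\).

We check that the hypotheses of Theorem \ref{Perturb} hold uniformly in \(s\). The 3-form \(\psi\) used for \(\phi_t\) also serves for \(\phi_t+s\eta\). Its norms are unchanged, since it vanishes on the neck. The curvature bound is unchanged too. A ball of radius \(\frac1{64}\) for the new metric either misses the support of \(\eta\) or lies in the flat neck. So the injectivity radius is at least the minimum of its old value, \(\frac1{64}\), and the injectivity radius of \(Y\). Hence one constant \(A\) works for all \(s\ge0\) and all small \(t\).

Consequently, for all sufficiently small \(t\) and \emph{all} \(s\ge0\), the class \([\phi_t]+sw\) contains a torsion-free form \(\tilde\phi_s\) such that
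\begin{equation}\label{bilip}
\tfrac12\,g_{\phi_t+s\eta}\le g_{\tilde\phi_s}\le2\,g_{\phi_t+s\eta}.
\end{equation}
Fix such a \(t\) and put \(\phi^{(n)}=(f^{-n})^*\tilde\phi_{nc}\). These forms are torsion-free, and they lie in \([\phi_t]_+\) by \eqref{orbit}. By \eqref{bilip}, their volumes grow at least linearly in \(n\).

It remains to identify the limit. The manifold \(M_J\) is the disjoint union of the slices \(Y\times\{u\}\) of the neck and two end pieces. By \eqref{bilip}, each of these sets has diameter at most \(D\) for the metric \(g_{\tilde\phi_s}\), where \(D\) is independent of \(s\). Choose a minimising geodesic from a point of one end piece to a point of the other. It meets every slice, so every point of \(M_J\) is within distance \(D\) of it. Its length tends to infinity with \(s\), by \eqref{bilip}. After rescaling to diameter one, the manifolds therefore converge to \([0,1]\).
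\end{proof}

\section{The unboundedness above of \(\CH\) on twisted connected sums}\label{TCS}

We recall the features of the construction that we need; see \cite[\S\S3--4]{CHNP} and \cite{Kov}. One starts with two simply connected, asymptotically cylindrical Calabi--Yau threefolds \(V_\pm\), whose cross-sections are products of a circle and a K3 surface. The manifolds \(S^1\times V_\pm\) are truncated and glued by a map which exchanges the two circles and identifies the K3 surfaces by a hyperk\"ahler rotation. The resulting closed manifold \(M\) is simply connected.

Cutting off the Calabi--Yau structures at a distance \(T\) along the ends gives a closed \g\ 3-form \(\phi_T\) on \(M\). The overlap of the two halves is a neck \(I\times Y\), where \(I\) is an interval with coordinate \(u\) and \(Y=T^2\times\Sigma\) for a K3 surface \(\Sigma\). On the neck,
\[
\phi_T=\dd u\w(\omega_{T^2}+\omega_\Sigma)+\rho ,
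\]
where \((\omega_{T^2}+\omega_\Sigma,\rho)\) is a product Calabi--Yau structure on \(Y\). For large \(T\) the class \([\phi_T]\) contains a torsion-free form \(\phi\), and \((M,\phi)\) is called a twisted connected sum.

\begin{proof}[Proof of Theorem \ref{TCS-Thm}]
Since \([\phi]_+=[\phi_T]_+\), we may work with \(\phi_T\). Rational classes are dense in \(H^2(\Sigma;\R)\). So there is a closed 2-form \(\kappa\) on \(\Sigma\), with rational class, which is so close to \(\omega_\Sigma\) that its \((1,1)\)-part is positive definite. Let \(\chi\ge0\) be a smooth, compactly supported function on \(I\) with integral one, and put
\[
\eta=\chi\,\dd u\w\kappa .
\]
Then \(\eta\) is inflating for \(\phi_T\). Its class \(w\) is rational, and for \(b\in H^4(M;\R)\) we have
\begin{equation}\label{pair}
\int_Mw\cup b=\pm\int_Y[\kappa]\cup b|_Y .
\end{equation}
The right-hand side is zero whenever \(b|_Y\) is pulled back from \(\Sigma\), because \(\dim\Sigma=4\).

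The class \(p_1(M)|_Y=p_1(Y)\) is pulled back from \(\Sigma\). Next let \(x\in H^2(M;\R)\). The torus \(T^2\times\{\mathrm{pt}\}\subset S^1\times V_+\) is the product of \(S^1\) with a loop in the simply connected manifold \(V_+\), so it is null-homologous. As \(H^2(Y)=H^2(T^2)\oplus H^2(\Sigma)\), it follows that \(x|_Y\) is pulled back from \(\Sigma\). The same is then true of \((x\cup y)|_Y\) for all \(x,y\in H^2(M;\R)\). By \eqref{pair}, \(w\in K(M)\).

On the other hand, \([\phi]\notin K(M)\) by (F2). So Proposition \ref{Crit} applies, and \(\CH\) is unbounded above on \([\phi]_+\).

Finally, suppose that \(b^2(M)=0\) and \(b^3(M)\ge3\). Then \(K(M)\) is the annihilator of \(p_1(M)\), and has dimension at least two. If \(a\) is irrational and \(\int_Mp_1(M)\cup a<0\), then by (F2) there is \(\lambda>0\) with \([\lambda\phi]\in a+K(M)\). The functional \(\CH\) is unbounded above on \([\lambda\phi]_+\), since \(\CH(\lambda\phi')=\lambda^{7/3}\CH(\phi')\). By Theorem \ref{Gen-Thm}, it is unbounded above on \(a_+\).
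\end{proof}

\section{The unboundedness above of \(\CH\) for holonomy \(\SU(3)\)}

Let \((M,\phi)\) be as in Theorem \ref{CY-Thm}. There is a parallel unit 1-form \(\theta\), and \(\phi=\theta\w\omega+\rho\) with \(\omega\) and \(\rho\) parallel. The metric is Ricci-flat, so by the splitting theorem \cite{CG} the universal cover of \(M\) is \(\R\times Y\), where \(Y\) is a closed, simply connected Calabi--Yau threefold. The isometry group of \(Y\) is finite by Bochner's theorem, and the deck transformations preserve \(\theta\), \(\omega\) and \(\rho\). Hence
\[
M=(S^1\times Y)/G ,
\]
where the finite group \(G\) acts on \(S^1\) by rotations and acts effectively on \(Y\), preserving its \(\SU(3)\)-structure. With real coefficients,
\begin{equation}\label{Kunneth}
H^1(M)=\R[\theta],\qquad H^2(M)=H^2(Y)^G,\qquad H^3(M)=\bigl([\theta]\cup H^2(Y)^G\bigr)\oplus H^3(Y)^G .
\end{equation}

Here \(M\) is not simply connected, and Dehn twists of \(Y\) take the place of Proposition \ref{Transv}.

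\begin{Lem}\label{Dehn}
For each non-zero \(x\in H^3(Y;\Q)^G\) there are a constant \(c\ne0\) and an orientation-preserving, \(G\)-equivariant diffeomorphism \(f\) of \(Y\) which acts trivially on \(H^2(Y;\R)\) and satisfies
\[
f^*b=b+c\left(\int_Yb\cup x\right)x\qquad\text{for all }b\in H^3(Y;\R).
\]
\end{Lem}

\begin{proof}
A non-trivial element of \(\SU(3)\) has at least two eigenvalues different from 1. So the set of points of \(Y\) with non-trivial stabiliser is a finite union of submanifolds of dimension at most two. Its complement \(Y^\circ\) is simply connected, and \(G\) acts freely on it. By the Hurewicz theorem and general position, a positive multiple of \(x\) is Poincar\'e dual to an immersed 3-sphere \(j\) in \(Y^\circ\).

Project \(j\) to \(Y^\circ/G\), whose fundamental group is \(G\). We use Wall's intersection and self-intersection invariants \cite[Thm.\ 5.2]{Wal},
\[
\lambda(j,j)\in\Z[G],\qquad \mu(j)\in\Z[G]/\langle g+g^{-1}\mid g\in G\rangle .
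\]
In this dimension, \(\lambda(j,j)\) reduces to \(2\mu(j)\) in the quotient, and \(\mu(j+j)=2\mu(j)+\lambda(j,j)\), where \(j+j\) is the connected sum. An immersed sphere with \(\mu=0\) is regularly homotopic to an embedding.

The coefficients of \(\lambda(j,j)\) are the intersection numbers \(j\cdot gj\) in \(Y\). They vanish, because \(x\) is \(G\)-invariant and the intersection form is skew. Hence \(\mu(j+j)=0\). Lifting the resulting embedding, we obtain an embedded 3-sphere \(S\subset Y^\circ\), dual to a positive multiple of \(x\), whose translates under \(G\) are pairwise disjoint.

Since \(\pi_2\SO(3)=0\), the sphere \(S\) has a tubular neighbourhood \(\SU(2)\times D^3\), which we take to be disjoint from its translates. Let \(e:D^3\to\SU(2)\) be a smooth map of degree one which equals 1 near the boundary. The map \((q,v)\mapsto(e(v)q,v)\) extends by the identity to a diffeomorphism \(h\) of \(Y\). It acts trivially on \(H_2(Y)\), since 2-cycles can be moved off the neighbourhood. It adds a copy of \(S\) to each transverse disc \(\{q\}\times D^3\), so \(h_*y=y\pm(y\cdot S)[S]\) on \(H_3(Y)\).

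Let \(f\) be the product of the maps \(ghg^{-1}\) for \(g\in G\), which have disjoint supports. Then \(f\) is equivariant. The group \(G\) preserves the orientation of \(Y\) and the real homology class of \(S\), so \(f_*y=y\pm|G|(y\cdot S)[S]\) in real homology. Dualising gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CY-Thm}]
We first construct torsion-free forms in an open cone of classes. By (F1), there is a neighbourhood \(\mathcal U\) of \([\rho]\) in \(H^3(Y;\R)^G\) and a smooth family of torsion-free forms \(\phi_b\), for \(b\in\mathcal U\), with
\[
[\phi_b]=[\theta\w\omega]+b,\qquad \phi_{[\rho]}=\phi .
\]
Since \(b^1(M)=1\), each \(\phi_b\) has a unique parallel unit 1-form \(\theta_b\) whose class is a positive multiple of \([\theta]\). Write \(\phi_b=\theta_b\w\omega_b+\rho_b\) as in \S\ref{Method}. All three forms are parallel and depend continuously on \(b\).

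By \eqref{Kunneth}, \([\omega_b]\in H^2(Y)^G\), and \([\rho_b]=b'+[\theta]\cup y\) for some \(b'\in H^3(Y)^G\) and \(y\in H^2(Y)^G\). The identity \(\omega_b\w\rho_b=0\) implies \([\omega_b]\cup y=0\) in \(H^4(Y)\). By the hard Lefschetz theorem, cup product with \([\omega]\) is injective on \(H^2(Y)\). After shrinking \(\mathcal U\), the same holds for \([\omega_b]\), and so \(y=0\). Comparing components in \eqref{Kunneth} now gives
\[
[\rho_b]=b,\qquad [\theta_b\w\omega_b]=[\theta\w\omega].
\]

For \(R>0\), define \(\phi_{b,R}=\theta_b\w\omega_b+R\rho_b\). Take a \g-basis for \(\phi_b\) whose first element is \(\theta_b\). Multiplying this element by \(R^{-2/3}\) and the other six by \(R^{1/3}\) gives a \g-basis for \(\phi_{b,R}\). The form \(\phi_{b,R}\) is parallel for the Levi-Civita connection of \(g_{\phi_b}\). This is therefore also the Levi-Civita connection of its own metric, and so \(\phi_{b,R}\) is torsion-free. Moreover
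\begin{equation}\label{cone}
[\phi_{b,R}]=[\theta\w\omega]+Rb,\qquad \CH(\phi_{b,R})=R^{4/3}\,\CH(\phi_b).
\end{equation}

The functional \(x\mapsto\int_Y[\rho]\cup x\) is non-zero on \(H^3(Y;\R)^G\), as one sees by taking \(x\) to be the class of the imaginary part of the holomorphic volume form. So we may choose a rational \(x\in\mathcal U\) on which it does not vanish. Let \(f\) be given by Lemma \ref{Dehn}, and note that \(f^*x=x\). After replacing \(f\) by its inverse if necessary, there is \(c'>0\) such that \((f^n)^*[\rho]=[\rho]+nc'x\) for all \(n\). The diffeomorphism \(\mathrm{id}\times f\) descends to a diffeomorphism \(F\) of \(M\), and
\[
(F^n)^*[\phi]=[\theta\w\omega]+R_nb_n,\qquad\text{where}\quad R_n=nc',\quad b_n=x+R_n^{-1}[\rho].
\]
As \(b_n\to x\), we have \(b_n\in\mathcal U\) for large \(n\). By \eqref{cone}, the torsion-free forms \((F^{-n})^*\phi_{b_n,R_n}\) lie in \([\phi]_+\). Their volumes are \(R_n^{4/3}\CH(\phi_{b_n})\), and these tend to infinity because \(\CH(\phi_{b_n})\to\CH(\phi_x)>0\).
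\end{proof}

\end{document}
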